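# Controlled Simplicial Modules and Nil-Invariance of the Farrell-Jones Obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ullmann proved that controlled modules over a simplicial ring $R$ form a Waldhausen category, and that passing from finite to finitely dominated modules changes the K-theory only by enlarging $K_0$. We determine the stable homotopy theory of these categories, compute the enlargement, split all homotopy idempotents and prove a connectivity estimate.

For the control space that carries the obstruction to the Farrell-Jones Conjecture we show, for every group, that the K-theory depends only on $\pi_0R$ modulo nilpotent ideals. The corresponding statement about assembly maps holds for all connective ring spectra and for twisted coefficients. In particular, the Farrell-Jones Conjecture for Waldhausen's A-theory is equivalent to the conjecture for the integral group ring. It therefore holds for all finitely generated one-relator groups.

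## 1 Introduction

Let $G$ be a group, $X$ a free $G$-equivariant control space and $R$ a simplicial ring. Ullmann [U] constructed a category $\mathcal C^G(X;R)$ of controlled cellular $R$-modules over $X$. It has full subcategories $\mathcal C_f\subseteq\mathcal C_{hf}\subseteq\mathcal C_{hfd}$ of bl-finite, homotopy bl-finite and homotopy bl-finitely dominated modules. His main theorems say that these are Waldhausen categories, and that $K_i(\mathcal C_f)\to K_i(\mathcal C_{hfd})$ is bijective for $i\ge1$ and injective for $i=0$.

He left open whether homotopy idempotents split, and hence whether $K_0(\mathcal C_{hfd})$ is the expected group [U, 8.3]. He also left open whether Waldhausen's connectivity estimate has a controlled analogue [U, 1.1.5]. Our first theorem sharpens his result and answers these questions.

The $0$-dimensional bl-finite modules form a simplicially enriched additive category $\mathcal A(X;R)$. Write $\mathbb K(X;R)$ for its nonconnective K-theory. Let $\mathcal A_0=\mathcal A(X;\pi_0R)$, which is an ordinary additive category, and let $\mathcal A_0^\wedge$ be its idempotent completion.

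**Theorem 1.** *For all $G$, $X$ and $R$ the following hold.*

1. *Every idempotent splits in the homotopy category of $\mathcal C^G(X;R)$, and likewise in that of $\mathcal C_{hfd}$.*
2. *Inverting the homotopy equivalences and the suspension in $\mathcal C_{hfd}$ yields the $\infty$-category of perfect $\mathcal A(X;R)$-modules. The spectrum $K(\mathcal C_{hfd})$ is the connective cover of $\mathbb K(X;R)$.*
3. *The map $K_0(\mathcal C_f)\to K_0(\mathcal C_{hfd})$ is isomorphic to $K_0(\mathcal A_0)\to K_0(\mathcal A_0^\wedge)$. A module in $\mathcal C_{hfd}$ is homotopy bl-finite if and only if its class in the cokernel vanishes.*
4. *For $n\ge1$, an $n$-connected map $R\to R'$ induces $(n+1)$-connected maps on $K(\mathcal C_f)$, on $K(\mathcal C_{hfd})$ and on $\mathbb K(X;-)$.*

These categories were built in order to repeat the proofs of the Farrell-Jones Conjecture with simplicial coefficients. For a family $\mathcal V$ of subgroups of $G$, let $\Phi_{\mathcal V}(R)$ be the cofiber of the assembly map
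$$\operatorname*{colim}_{G/H,\ H\in\mathcal V}\mathbb K(R[H])\longrightarrow\mathbb K(R[G]).$$
The conjecture asserts that $\Phi_{\mathcal{VC}}(R)=0$, where $\mathcal{VC}$ is the family of virtually cyclic subgroups. Controlled algebra approaches it through the *obstruction space* $X_{\mathcal V}=E_{\mathcal V}G\times G\times[1,\infty)$. Over this space we improve part 4 from an estimate to an equivalence. This is our main result.

**Theorem 2.** *Let $G$ be any group and let $\mathcal V$ contain all cyclic subgroups. For every simplicial ring $R$ and every nilpotent ideal $I\subseteq\pi_0R$, the maps*
$$\mathbb K(X_{\mathcal V};R)\to\mathbb K(X_{\mathcal V};\pi_0R)\to\mathbb K(X_{\mathcal V};\pi_0R/I)$$
*are equivalences, and these spectra are equivalent to $\Phi_{\mathcal V}(R)$. In particular, for all $i\geq 0$,*
$$K_i\big(\mathcal C^G_f(X_{\mathcal V};R)\big)\cong K_i\big(\mathcal A(X_{\mathcal V};\pi_0R)\big).$$

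Theorem 2 rests on a statement about assembly maps which is not confined to simplicial rings.

**Theorem 3.** *Let $G$ be any group and let $\mathcal V$ contain all cyclic subgroups. Let $R\to R'$ be a map of connective ring spectra which on $\pi_0$ is surjective with nilpotent kernel. Then $\Phi_{\mathcal V}(R)\to\Phi_{\mathcal V}(R')$ is an equivalence.*

*If $\mathcal V$ omits a cyclic subgroup, the conclusion fails for the square-zero extension $\mathbb Q\oplus\mathbb Q[1]\to\mathbb Q$.*

Thus, for every group, the Farrell-Jones Conjecture for a simplicial ring or connective ring spectrum $R$ is equivalent to the conjecture for $\pi_0R$. We do not prove the conjecture for discrete rings, and we do not treat nonconnective ring spectra.

### 1.1 Results of independent interest

**1.1.1 A-theory.** Theorem 3 has a twisted version, Theorem 3.2.2. It implies that the A-theoretic assembly map of a connected space $Y$ has the same cofiber as the K-theoretic assembly map of $\mathbb Z[\pi_1Y]$ (Corollary 7.1.1).

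**1.1.2 Descent in the coefficients.** The functor $\Phi_{\mathcal V}$ satisfies excision and cdh descent, although K-theory satisfies neither. This reduces the conjecture for commutative rings to the case of henselian valuation rings (Corollary 7.2.1).

**1.1.3 One-relator groups.** Our reduction works one coefficient ring at a time. It therefore applies to results that are known only for regular rings. Corollary 7.3.1 uses this for one-relator groups and for Waldhausen's class $Cl$.

### 1.2 The idea of the proof

A bl-finite module is built in finitely many steps from suspensions of $0$-dimensional modules. Maps between the latter are controlled matrices, whose homotopy groups can be computed entry by entry. Together with an Eilenberg swindle, this gives Theorem 1.

The cyclic bar construction sees a $G$-set only through the fixed sets of single elements. Hence topological Hochschild homology is assembled from the cyclic subgroups. Modulo each prime, and also rationally, the relative K-theory of a nilpotent extension arises from topological Hochschild homology by a functor that preserves colimits. This gives Theorem 3.

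Theorem 2 for discrete rings follows from Theorem 3. We pass to simplicial rings by working degreewise along a Postnikov tower, and Theorem 1 provides the convergence.

### 1.3 Structure of this article

Sections 2 and 3 contain the definitions, the results we quote and the general form of Theorem 3. Sections 4, 5 and 6 prove Theorems 1, 3 and 2, in this order. Section 7 gives applications.

### 1.4 Previous results

The controlled model of the assembly map for discrete rings is due to Bartels, Farrell, Jones and Reich [BFJR]. Ullmann reports an analogue for simplicial rings from his thesis [U, 9.2], which we do not use. Controlled methods were carried over to A-theory in [UW, ELPUW] and to $\infty$-categorical coefficients in [BCKW].

The strongest general result we know is that of Bunke, Kasprowski and Winges [BKW]. They allow arbitrary stable coefficients, including nonconnective ones. They treat Dress-Farrell-Hsiang-Jones groups and the groups obtained from these by inheritance properties. Our theorems make no assumption on the group.

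Assembly from cyclic subgroups is an equivalence for Hochschild and cyclic homology by Lück and Reich [LR], and for THH by Lück, Reich, Rognes and Varisco [LRRV1]. Lemma 5.2.1 adapts their argument. For TC the statement is false in general [LRRV2].

The closest precursor of Theorem 3 is due to Land, Mathew, Meier and Tamme [LMMT, Proposition 4.32], who also credit Varisco. Using [CMM], they show that cyclic assembly holds for TC modulo $p$, and they deduce the $T(n)$-local conjecture for $n\ge2$. The mod $p$ half of Lemma 5.1.1 is their argument combined with the Dundas-Goodwillie-McCarthy theorem. We are not aware of an earlier account of the integral statement, of its twisted and controlled forms, or of the corollaries in Section 7.

The swindle in Lemma 4.2.1 is a controlled form of Freyd's [Fr]. Recovering a stable category from a connective additive subcategory belongs to Bondarko's theory of weight structures; see [ES]. Computing relative K-theory degreewise is an idea of Goodwillie [G2].

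### 1.5 Conventions

A map is *$n$-connected* if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. We write $K$ for connective and $\mathbb K$ for nonconnective K-theory. Colimits and smash products of spectra are derived. Diagrams of spectral categories may be homotopy coherent. Rings are associative and unital. Questions of size are handled as in [U, 8.1].

## 2 Controlled modules

### 2.1 Ullmann's categories

A *free $G$-equivariant control space* is a Hausdorff space $X$ with a free $G$-action and two further pieces of data.

- A set $\mathcal E$ of symmetric invariant subsets of $X\times X$ containing the diagonal. The union and the composite of two members each lie in a member.
- A set $\mathcal F$ of invariant subsets of $X$. The union of two members lies in a member, and so does each $\mathcal E$-thickening of a member.

Consider simplicial $R$-modules built from cells $R[\Delta^n]$, with a $G$-action permuting the cells and an equivariant map $\kappa$ from the set of cells to a member of $\mathcal F$. Let $\langle x\rangle$ be the smallest cellular submodule containing $x$. An equivariant module map $f$ is *controlled* if there is $E\in\mathcal E$ with $(\kappa e,\kappa e')\in E$ for all cells $e$ and all cells $e'$ of $\langle f(e)\rangle$.

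The objects of $\mathcal C=\mathcal C^G(X;R)$ are the modules whose identity is controlled. The morphisms are the controlled maps.

For a simplicial set $L$, the module $M[L]=M\otimes\mathbb Z[L]$ is again an object. The simplicial abelian groups
$$\operatorname{HOM}(M,N)_q=\operatorname{Hom}_{\mathcal C}(M[\Delta^q],N)$$
enrich $\mathcal C$. For finite $L$ we have $\operatorname{HOM}(M[L],N)=\operatorname{HOM}(M,N)^L$. Cofibrations are the maps isomorphic to cellular inclusions. Weak equivalences are the homotopy equivalences.

A module is *bl-finite* if it is finite-dimensional and each point of $X$ has a neighborhood carrying only finitely many cells. These modules form $\mathcal C_f$. The modules homotopy equivalent to them form $\mathcal C_{hf}$, and their homotopy retracts form $\mathcal C_{hfd}$ [U, Lemma 7.4.2].

**Theorem 2.1.1** (Ullmann).

1. *The four categories are Waldhausen categories with a cylinder functor satisfying the cylinder axiom, and the inclusions are exact. The map $K_i(\mathcal C_f)\to K_i(\mathcal C_{hfd})$ is bijective for $i\ge1$ and injective for $i=0$.*
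2. *For a cellular inclusion $A\to M$ and any object $P$, the maps*
$$\operatorname{HOM}(M,P)\to\operatorname{HOM}(A,P),\qquad\operatorname{HOM}(P,M)\to\operatorname{HOM}(P,M/A)$$
*are Kan fibrations.*

Part 1 is stated in [U, Sections 3 and 4]. Part 2 restates the horn-filling lemmas [U, 6.3.1 and 6.7.2].

**Remark 2.1.2.** The thickening axiom can be dropped if all members of $\mathcal F$ are closed. Each of our categories is then the directed union of the full subcategories belonging to the control spaces $(F,\mathcal E|_F,\{F\})$, and Theorem 2.1.1 passes to the union. We admit such $X$ throughout, because the obstruction space need not satisfy that axiom.

### 2.2 Zero-dimensional modules

An object of $\mathcal A(X;R)$ is given by a locally finite $G$-set $S$ over $X$ with support in a member of $\mathcal F$. Thus the objects do not depend on $R$. If $S_0\subseteq S$ is a set of orbit representatives, then
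$$\operatorname{HOM}(R[S],R[T])=\bigcup_{E\in\mathcal E}\ \prod_{s\in S_0}\ \bigoplus_{\substack{t\in T\\(\kappa s,\kappa t)\in E}}R,\tag{1}$$
and composition is matrix multiplication.

The right-hand side of (1) is an exact functor of abelian groups, applied degreewise to $R$. Its $i$th homotopy group is therefore the same functor applied to $\pi_iR$. In particular, $\pi_0\mathcal A(X;R)=\mathcal A(X;\pi_0R)$.

### 2.3 The obstruction space

Let $Z$ be a $G$-CW model for $E_{\mathcal V}G$, and put $X_{\mathcal V}=Z\times G\times[1,\infty)$. The set $\mathcal E$ is pulled back from the equivariant continuous control structure on $Z\times[1,\infty)$ of [BFJR, Section 2]. The set $\mathcal F$ consists of the subsets $G\cdot L\times[1,\infty)$ with $L\subseteq Z\times G$ compact. These subsets are closed and locally compact.

## 3 Algebraic K-theory and assembly maps

### 3.1 Connective spectral categories

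A small spectral category $\mathcal D$ is *connective* if all its morphism spectra are. Categories enriched in simplicial abelian groups give examples, by way of Eilenberg-MacLane spectra. We evaluate localizing invariants, such as $\mathbb K$, THH and TC, on the stable $\infty$-category $\operatorname{Perf}\mathcal D$ of perfect modules [BGT]. For an invariant $E$ and a functor $f$, we write $E(f)$ for the fiber of the induced map.

**Definition 3.1.1.** A functor $\mathcal D\to\mathcal D'$ of connective spectral categories is a *nilpotent extension* if it is bijective on objects, $\pi_0\mathcal D\to\pi_0\mathcal D'$ is full, and the kernel $I$ of the latter satisfies $I^N=0$ for some $N$.

The truncation $\mathcal D\to\pi_0\mathcal D$ is an example, natural in $\mathcal D$.

A localizing invariant is *truncating* if it inverts $A\to\pi_0A$ for every connective ring spectrum $A$. Let HC, HN and HP denote the homotopy orbits, homotopy fixed points and Tate construction of the circle action on $\mathrm{THH}\otimes\mathbb Q$. They form a fiber sequence $\Sigma\mathrm{HC}\to\mathrm{HN}\to\mathrm{HP}$.

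We quote five results.

**(Q1)** Suppose an idempotent complete stable $\infty$-category is generated as a thick subcategory by a full additive subcategory $\mathcal D$ with connective mapping spectra. Then it is equivalent to $\operatorname{Perf}\mathcal D$, and exact functors out of it are determined by their restrictions to $\mathcal D$. This is Morita theory; see [ES, Section 2].

**(Q2)** For $n\ge1$, an $n$-connected map of connective ring spectra induces an $(n+1)$-connected map on $\mathbb K$. This is Waldhausen's estimate; see [LT, Lemma 2.4].

**(Q3)** The following localizing invariants are truncating:

- the fiber of the trace $\mathbb K\to\mathrm{TC}$ [DGM];
- the fiber of the Chern character $\mathbb K\otimes\mathbb Q\to\mathrm{HN}$ [G2];
- HP [G1].

For this formulation see [LT, Section 3].

**(Q4)** Truncating invariants invert nilpotent extensions. This is the main theorem of [ES], which extends the case of ring spectra in [LT].

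**(Q5)** For each prime $p$, the functor $\mathrm{TC}/p$ from connective cyclotomic spectra to spectra preserves all colimits [CMM, Theorem 2.7].

### 3.2 Assembly with twisted coefficients

**Definition 3.2.1.** A *$G$-graded spectral category* $\mathcal B$ consists of a set of objects and of spectra $\mathcal B_g(x,y)$ for $g\in G$, with associative and unital compositions
$$\mathcal B_g(y,z)\wedge\mathcal B_h(x,y)\to\mathcal B_{gh}(x,z).$$
For a $G$-set $S$, let $\mathcal B*S$ be the spectral category whose objects are the pairs $(x,s)$ with $s\in S$, and whose morphism spectra are
$$(\mathcal B*S)\big((x,s),(y,t)\big)=\bigvee_{g:\ gs=t}\mathcal B_g(x,y).$$
Let $\mathrm{Or}_{\mathcal V}G\subseteq\mathrm{Or}\,G$ be the category of orbits with isotropy in $\mathcal V$. Define
$$\Phi_{\mathcal V}(\mathcal B)=\operatorname{cofib}\Big(\operatorname*{colim}_{S\in\mathrm{Or}_{\mathcal V}G}\mathbb K(\mathcal B*S)\to\mathbb K(\mathcal B*G/G)\Big).$$

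A ring spectrum $R$ gives a graded category with one object and $\mathcal B_g=R$. This recovers the assembly map of Davis and Lück [DL] from the introduction. A spectral category $\mathcal D$ with $G$-action gives $\mathcal B_g(x,y)=\mathcal D(gx,y)$, which includes the coefficients of Bartels and Reich [BR].

We call a graded functor a nilpotent extension if it becomes one after applying $-*G/G$. It then becomes one after applying $-*S$ for every $S$, with the same exponent $N$.

**Theorem 3.2.2.** *Let $\mathcal V$ contain all cyclic subgroups of $G$. Then every nilpotent extension $\mathcal B\to\mathcal B'$ of connective $G$-graded spectral categories induces an equivalence $\Phi_{\mathcal V}(\mathcal B)\to\Phi_{\mathcal V}(\mathcal B')$. In particular, $\Phi_{\mathcal V}(\mathcal B)\simeq\Phi_{\mathcal V}(\pi_0\mathcal B)$.*

So the conjecture with coefficients in additive categories implies the conjecture with coefficients in connective spectral categories with $G$-action.

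### 3.3 The controlled model for discrete rings

For a discrete ring $R$, let $\mathcal O(R)$ be the additive category of $G$-invariant free modules over $X_{\mathcal V}$ from [BFJR]. Its objects have support in a member of $\mathcal F$ and finite rank over compact sets. Its morphisms are the invariant controlled matrices with finite rows and columns.

**Theorem 3.3.1** ([BFJR]). *There is an equivalence $\mathbb K(\mathcal O(R))\simeq\Phi_{\mathcal V}(R)$, natural in the discrete ring $R$.*

The result is phrased there in terms of germs at infinity: the map induced by $Z\to\mathrm{pt}$ on the K-theory of germ categories is the suspension of the assembly map. The germ category is the Karoubi quotient of $\mathcal O(R)$ by a subcategory whose K-theory does not depend on $Z$. For $Z=\mathrm{pt}$, the category $\mathcal O(R)$ has an Eilenberg swindle. This gives the form above; compare [BLR, Section 3]. All these constructions are functorial in $R$.

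## 4 Proofs I: the homotopy theory of controlled modules

### 4.1 Stabilization

Let $\mathcal C_?$ be one of the four categories, and let $\mathbf C_?$ be the coherent nerve of its simplicial enrichment. The objects $M[\Delta^1]$ are tensors with $\Delta^1$. Hence $\mathbf C_?$ is the $\infty$-categorical localization of $\mathcal C_?$ at the homotopy equivalences [HA, Proposition 1.3.4.7].

**Lemma 4.1.1.** *The $\infty$-category $\mathbf C_?$ is pointed and has finite colimits, which agree with those of $\mathbf C$. Its suspension functor is fully faithful.*

*Proof.* The functors $(-)[\Delta^q]$ preserve pushouts along cofibrations. By Theorem 2.1.1(2), $\operatorname{HOM}(-,P)$ therefore takes such a pushout to a pullback along a Kan fibration. So these squares are pushouts in $\mathbf C_?$ and in $\mathbf C$. The mapping cylinder replaces any map by a cofibration, and the zero module is a zero object. This gives all finite colimits.

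Let $CN$ be the mapping cylinder of $N\to0$. It is contractible, and $\Sigma N=CN/N$. By Theorem 2.1.1(2), the map $\operatorname{HOM}(M,CN)\to\operatorname{HOM}(M,\Sigma N)$ is a Kan fibration. Its fiber is $\operatorname{HOM}(M,N)$, because a controlled map with image in a cellular submodule is controlled as a map to that submodule. Hence
$$\operatorname{HOM}(M,N)\to\Omega\operatorname{HOM}(M,\Sigma N)\simeq\operatorname{HOM}(\Sigma M,\Sigma N)$$
is an equivalence. ∎

Put
$$\mathbf S_?=\operatorname{colim}\big(\mathbf C_?\xrightarrow{\Sigma}\mathbf C_?\xrightarrow{\Sigma}\cdots\big).$$
This $\infty$-category is stable. By the lemma it contains $\mathbf C_?$ as a full subcategory, and it is a full stable subcategory of $\mathbf S$.

**Lemma 4.1.2.** *There is a natural equivalence $K(\mathcal C_?)\simeq K(\mathbf S_?)$.*

*Proof.* The Waldhausen category $\mathcal C_?$ has functorial factorizations, and its weak equivalences are exactly the maps that become invertible in the homotopy category. Such a category has the same K-theory as its $\infty$-categorical localization [BGT, Section 7.2]. By additivity, suspension induces $-1$ on $K(\mathbf C_?)$. Finally, $K$ commutes with filtered colimits. ∎

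### 4.2 Homotopy idempotents

The module $M[\mathbb N]$ need not be a coproduct in $\mathcal C$, since infinitely many maps need not have a common control condition. The following swindle uses only finitely many maps.

**Lemma 4.2.1.** *Every idempotent $e\in\pi_0\operatorname{HOM}(M,M)$ splits through an object $Q$ of $\mathcal C$. If $M$ lies in $\mathcal C_{hfd}$, then so does $Q$.*

*Proof.* Let $f\colon M\to M$ be controlled, and let $u$ be an endomorphism of the abelian group $\mathbb Z[\mathbb N]$. Then $f\otimes u$ is an endomorphism of $M[\mathbb N]$ with the same control as $f$. The same holds for homotopies. We obtain a ring homomorphism
$$\pi_0\operatorname{HOM}(M,M)\otimes\operatorname{End}(\mathbb Z[\mathbb N])\to\pi_0\operatorname{HOM}(M[\mathbb N],M[\mathbb N]).$$

Let $s$ and $t$ be the upward and downward shifts of $\mathbb Z[\mathbb N]$. Then $ts=1$ and $st=1-p$, where $p$ is the projection to the zeroth summand. Set
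$$\theta=(1-e)\otimes1+e\otimes s,\qquad\theta'=(1-e)\otimes1+e\otimes t.$$
In the homotopy category we have $\theta'\theta=1$ and $\theta\theta'=1-e\otimes p$.

Let $Q\in\mathcal C$ be the mapping cone of a representative of $\theta$. In the triangulated homotopy category of $\mathbf S$, the cone of a split monomorphism is a complement to it. So there are maps $i\colon Q\to M[\mathbb N]$ and $q\colon M[\mathbb N]\to Q$ with $qi=1$ and $iq=e\otimes p$. By Lemma 4.1.1, they lie in the homotopy category of $\mathcal C$.

Let $j$ and $r$ be the inclusion of and the projection to the zeroth copy of $M$. Then $(ri)(qj)=r(e\otimes p)j=e$. Since $i=(e\otimes p)i$, we also have
$$(qj)(ri)=q(1\otimes p)i=qi=1.$$
Thus $e$ splits through $Q$. The last claim holds because $\mathcal C_{hfd}$ is closed under homotopy retracts. ∎

### 4.3 Generators

**Proposition 4.3.1.** *The stable subcategory of $\mathbf S$ generated by $\mathcal A=\mathcal A(X;R)$ is $\mathbf S_f$. There is an equivalence $\operatorname{Perf}\mathcal A\simeq\mathbf S_{hfd}$ which is compatible with change of rings.*

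*Proof.* Let $M$ be bl-finite, with skeleta $M^n$. Let $P_n\in\mathcal A$ be the module whose $0$-cells are the $n$-cells of $M$, placed at the same points of $X$. Then
$$M^n/M^{n-1}\cong P_n[\Delta^n]/P_n[\partial\Delta^n]\simeq\Sigma^nP_n.$$
The skeletal filtration is finite, which proves the first claim.

It follows that $\mathcal A$ generates $\mathbf S_{hfd}$ as a thick subcategory. Every object of $\mathbf S_{hfd}$ is a shift of an object of $\mathbf C_{hfd}$. By Lemma 4.2.1, idempotents split in the homotopy category of $\mathbf S_{hfd}$. Hence $\mathbf S_{hfd}$ is idempotent complete [HA, Lemma 1.2.4.6].

Let $P,P'\in\mathcal A$ and $k\ge1$. The module $\Sigma^kP'$ vanishes in simplicial degree $0$, while $P$ is generated by $0$-simplices. So every map $P\to\Sigma^kP'$ is zero, and the mapping spectrum from $P$ to $P'$ is connective. Now (Q1) gives the equivalence. It also gives the compatibility, since $R'\otimes_R-$ is exact and restricts to $\mathcal A(X;R)\to\mathcal A(X;R')$. ∎

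### 4.4 Proof of Theorem 1

Part 1 is Lemma 4.2.1. Part 2 follows from Lemma 4.1.2 and Proposition 4.3.1.

Let $R\to R'$ be $n$-connected with $n\geq1$. By (1), it induces an $n$-connected map on the simplicial endomorphism ring of each object of $\mathcal A$. The category $\operatorname{Perf}\mathcal A$ is the filtered union, over finite sets of objects, of the subcategories
$$\operatorname{Perf}\operatorname{End}(P_1\oplus\dots\oplus P_k).$$
Since $\mathbb K$ commutes with filtered colimits, (Q2) shows that $\mathbb K(X;R)\to\mathbb K(X;R')$ is $(n+1)$-connected. By part 2, the same holds for $K(\mathcal C_{hfd})$.

Applying this to the $1$-connected map $R\to\pi_0R$ gives $K_0(\mathcal C_{hfd})\cong K_0(\mathcal A_0^\wedge)$. The group $K_0(\mathcal C_f)$ injects into this group by Theorem 2.1.1(1). By Proposition 4.3.1, its image is generated by the classes of the objects of $\mathcal A$. The group $K_0(\mathcal A_0)$ injects by cofinality and has the same image. This proves the first claim of part 3.

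In particular, $K_0(\mathcal C_f)$ depends only on $\pi_0R$. The higher K-groups of $\mathcal C_f$ and $\mathcal C_{hfd}$ agree, so part 4 is complete.

It remains to treat the finiteness obstruction. The class of a homotopy bl-finite module clearly comes from $K_0(\mathcal C_f)$. Conversely, suppose that the class of $M\in\mathcal C_{hfd}$ does. By Thomason's theorem [T, Theorem 2.1], an object belongs to a dense triangulated subcategory as soon as its $K_0$-class comes from that subcategory. So $M$ is equivalent to an object of $\mathbf S_f$, and $\Sigma^kM\in\mathcal C_{hf}$ for some $k\geq0$.

By descending induction, it suffices to show that $N\in\mathcal C_{hfd}$ and $\Sigma N\in\mathcal C_{hf}$ imply $N\in\mathcal C_{hf}$. Write $N$ as the image of a homotopy idempotent $e$ on a bl-finite module. The cone of $1-e$ is $N\oplus\Sigma N$, which therefore lies in $\mathcal C_{hf}$. Then so does $N$, being the cone of $\Sigma N\to N\oplus\Sigma N$. ∎

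## 5 Proofs II: assembly maps

### 5.1 Relative K-theory and colimits

Let $f$ be a nilpotent extension. By (Q3) and (Q4), there are natural equivalences
$$\mathbb K(f)\simeq\mathrm{TC}(f),\qquad\mathbb K(f)\otimes\mathbb Q\simeq\mathrm{HN}(f)\simeq\Sigma\mathrm{HC}(f).\tag{2}$$

**Lemma 5.1.1.** *Let $f_j\colon\mathcal D_j\to\mathcal D'_j$ be a diagram of nilpotent extensions indexed by a small category $J$, and let $J_0\subseteq J$ be a subcategory. Suppose that*
$$\operatorname*{colim}_{J_0}\mathrm{THH}(\mathcal D_j)\to\operatorname*{colim}_{J}\mathrm{THH}(\mathcal D_j)$$
*and the corresponding map for $\mathcal D'$ are equivalences. Then so is*
$$\operatorname*{colim}_{J_0}\mathbb K(f_j)\to\operatorname*{colim}_{J}\mathbb K(f_j).$$

*Proof.* Let $C$ be the cofiber of the last map. The forgetful functor from cyclotomic spectra to spectra preserves colimits and detects equivalences. So the two maps in the hypothesis are equivalences of connective cyclotomic spectra.

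By (Q5), the hypothesis remains true with $\mathrm{TC}/p$ in place of THH. Taking fibers and using the first part of (2), we get $C/p=0$ for every prime $p$. Hence $C\simeq C\otimes\mathbb Q$.

Rationalization and homotopy orbits preserve colimits, so the hypothesis also remains true with HC in place of THH. The second part of (2) now gives $C\otimes\mathbb Q=0$. ∎

### 5.2 Topological Hochschild homology

**Lemma 5.2.1.** *Let $\mathcal V$ contain all cyclic subgroups, and let $\mathcal B$ be a $G$-graded spectral category. Then*
$$\operatorname*{colim}_{S\in\mathrm{Or}_{\mathcal V}G}\mathrm{THH}(\mathcal B*S)\to\mathrm{THH}(\mathcal B*G/G)$$
*is an equivalence.*

*Proof.* The spectrum $\mathrm{THH}(\mathcal D)$ is naturally the realization of the cyclic bar construction [BM]
$$[q]\mapsto\bigvee_{d_0,\dots,d_q}\mathcal D(d_1,d_0)\wedge\mathcal D(d_2,d_1)\wedge\dots\wedge\mathcal D(d_0,d_q).\tag{3}$$
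Realization commutes with colimits, so we may fix $q$.

For $\mathcal D=\mathcal B*S$, expand the morphism spectra in (3). The summands are indexed by objects $x_i$, group elements $g_i$ and points $s_i\in S$ with $g_is_{i+1}=s_i$, where $i$ is read modulo $q+1$. Given the $g_i$, such a tuple of points is determined by $s_0$. The only condition on $s_0$ is that $g_0\cdots g_q$ fixes it. Hence, naturally in $S$, the spectrum of $q$-simplices is
$$\bigvee_{x_0,\dots,x_q}\ \bigvee_{g_0,\dots,g_q}\big(S^{g_0\cdots g_q}\big)_+\wedge\mathcal B_{g_0}(x_1,x_0)\wedge\dots\wedge\mathcal B_{g_q}(x_0,x_q).$$

It remains to show, for each $g\in G$, that the functor $S\mapsto S^g$ on $\mathrm{Or}_{\mathcal V}G$ has contractible homotopy colimit. This functor is corepresented by $G/\langle g\rangle$, which lies in $\mathrm{Or}_{\mathcal V}G$. Its homotopy colimit is therefore the nerve of a category with an initial object. ∎

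### 5.3 Proofs of Theorems 3.2.2 and 3

*Proof of Theorem 3.2.2.* Apply Lemma 5.1.1 to the nilpotent extensions $f_S\colon\mathcal B*S\to\mathcal B'*S$, with $J=\mathrm{Or}\,G$ and $J_0=\mathrm{Or}_{\mathcal V}G$. The object $G/G$ is terminal in $J$, so Lemma 5.2.1 verifies the hypothesis. Therefore
$$\operatorname*{colim}_{S\in\mathrm{Or}_{\mathcal V}G}\mathbb K(f_S)\to\mathbb K(f_{G/G})\tag{4}$$
is an equivalence. The cofiber of (4) is the fiber of $\Phi_{\mathcal V}(\mathcal B)\to\Phi_{\mathcal V}(\mathcal B')$. ∎

*Proof of Theorem 3.* The first claim is the case $\mathcal B_g=R$ of Theorem 3.2.2.

For the second claim, let $R=\mathbb Q\oplus\mathbb Q[1]$ and $R'=\mathbb Q$. The fiber of $\mathrm{THH}(R)\to\mathrm{THH}(\mathbb Q)$ has lowest homotopy group $\mathbb Q$, in degree $1$. We have $\mathrm{THH}(R[H])\simeq\mathrm{THH}(R)\wedge LBH_+$, and the components of the free loop space $LBH$ are the conjugacy classes of $H$.

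By (2), the lowest homotopy group of $\mathbb K(f_{G/H})\otimes\mathbb Q$ thus lies in degree $2$. It is, naturally in $G/H$, the rational vector space on the conjugacy classes of $H$. So the image of (4) on $\pi_2\otimes\mathbb Q$ is spanned by the conjugacy classes of those $g$ with $\langle g\rangle\in\mathcal V$. If $\mathcal V$ omits a cyclic subgroup, then (4) is not an equivalence. ∎

## 6 Proofs III: the obstruction category

### 6.1 From discrete to simplicial rings

We need the following standard model of the Postnikov tower.

**Lemma 6.1.1.** *A simplicial ring $R$ has simplicial ideals $I_1\supseteq J_1\supseteq I_2\supseteq J_2\supseteq\cdots$ such that:*

1. *$R\to R/I_n$ is $n$-connected;*
2. *$R/I_1\to\pi_0R$ and $R/I_{n+1}\to R/J_n$ are weak equivalences;*
3. *$I_n\cdot I_n\subseteq J_n$ in each simplicial degree.*

*Proof.* Let $I_n$ consist of the simplices $x\in R_q$ with $\alpha^*x=0$ for all $\alpha\colon[k]\to[q]$ with $k<n$. This is an ideal, since each $\alpha^*$ is a ring homomorphism. Its normalized chain complex vanishes below degree $n$, consists of the cycles in degree $n$, and agrees with that of $R$ above degree $n$. Thus $\pi_iI_n=\pi_iR$ for $i\ge n$, and $\pi_iI_n=0$ otherwise.

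The Dold-Kan correspondence gives a surjection $I_n\to K(\pi_nR,n)$. Let $J_n$ be its kernel. A simplex of $K(\pi_nR,n)$ is determined by its $n$-dimensional faces. So $x\in I_n$ lies in $J_n$ exactly when $\alpha^*x$ represents zero in $\pi_nR$ for all $\alpha\colon[n]\to[q]$. Hence $I_{n+1}\subseteq J_n$, and this inclusion is a weak equivalence. This proves 1 and 2.

By this description, the multiplicative claims need only be checked in degree $n$. Suppose $y=d_0z$, where $d_iz=0$ for all $i>0$, and let $r\in R_n$. Then $ry=d_0(s_0r\cdot z)$, and the other faces of $s_0r\cdot z$ vanish. The same argument applies to $yr$. So $J_n$ is an ideal.

Finally, two $n$-simplices $x,y$ of $I_n$ are pointed maps $S^n\to R$. Their product factors through the diagonal $S^n\to S^n\wedge S^n$, whose realization is nullhomotopic because $n\ge1$. Hence $xy\in J_n$. ∎

**Proposition 6.1.2.** *Let $X$ be a control space such that $\mathbb K(X;-)$ inverts every surjection of discrete rings with square-zero kernel. Then $\mathbb K(X;R)\to\mathbb K(X;\pi_0R)$ is an equivalence for every simplicial ring $R$.*

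*Proof.* Let $\varphi\colon B\to B'$ be a surjection of simplicial rings whose kernel has square zero in each degree. We first show that $\mathbb K(X;-)$ inverts $\varphi$.

Regard $B_q$ as a constant simplicial ring. There are ring maps
$$B_q\longrightarrow B^{\Delta^q}\xleftarrow{\ \simeq\ }B,$$
natural in $[q]\in\Delta^{op}$ and in $B$. The left one is a weak equivalence after realization in the $q$-direction. Indeed, in a fixed degree $k$ of the other simplicial direction it is the homotopy equivalence $B\to B^{\Delta^k}$.

Applying $\mathcal A(X;-)$ to $\varphi_q\to\varphi^{\Delta^q}$ gives a diagram indexed by $J=\Delta^{op}\times[1]$. By (1), it consists of nilpotent extensions, and all categories in it have the same objects.

Since the functor in (1) is exact, $\mathcal A(X;B_\bullet)\to\mathcal A(X;B^{\Delta^\bullet})$ is an equivalence on each morphism spectrum after realization. Wedges and finite smash products commute with realization. By (3), the map
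$$\big|\mathrm{THH}\,\mathcal A(X;B_\bullet)\big|\to\big|\mathrm{THH}\,\mathcal A(X;B^{\Delta^\bullet})\big|$$
is therefore an equivalence. The same holds for $B'$.

The subcategory $\Delta^{op}\times\{1\}$ is cofinal in $J$, so Lemma 5.1.1 applies with $J_0=\Delta^{op}\times\{0\}$. It gives
$$\big|\mathbb K(\mathcal A(X;\varphi_\bullet))\big|\simeq\big|\mathbb K(\mathcal A(X;\varphi^{\Delta^\bullet}))\big|\simeq\mathbb K(\mathcal A(X;\varphi)).$$
The left-hand side vanishes by assumption. So $\mathbb K(X;-)$ inverts $\varphi$.

Now consider the tower of Lemma 6.1.1. The functor $\mathbb K(X;-)$ inverts $R/J_n\to R/I_n$ by what we have just shown, and it inverts weak equivalences. Hence it inverts $R/I_n\to\pi_0R$ for every $n$. By Theorem 1(4), the map $\mathbb K(X;R)\to\mathbb K(X;R/I_n)$ is $(n+1)$-connected. So $\mathbb K(X;R)\to\mathbb K(X;\pi_0R)$ is $(n+1)$-connected for every $n$. ∎

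### 6.2 Proof of Theorem 2

For a discrete ring $R$, the category $\mathcal A(X_{\mathcal V};R)$ is naturally equivalent to $\mathcal O(R)$. Two points have to be checked.

First, the members of $\mathcal F$ are closed and locally compact. So the two notions of local finiteness agree.

Second, the matrices in (1) have finite columns, and we must show that they have finite rows. Fix a cell $c$ of the target. A controlled map changes the $[1,\infty)$-coordinate by a bounded amount. Over a bounded interval, the source has only finitely many orbits of cells. So the nonzero entries in the row of $c$ come from finitely many orbits $Gs_1,\dots,Gs_m$. The entry at $(c,gs_i)$ equals the entry at $(g^{-1}c,s_i)$. Since the action is free and the column of $s_i$ is finite, this entry is nonzero for only finitely many $g$.

Theorem 3.3.1 now gives $\mathbb K(X_{\mathcal V};R)\simeq\Phi_{\mathcal V}(R)$, naturally in the discrete ring $R$. By Theorem 3, the functor $\mathbb K(X_{\mathcal V};-)$ inverts surjections of discrete rings with nilpotent kernel. This gives the second equivalence in Theorem 2, and Proposition 6.1.2 gives the first.

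For a simplicial ring $R$, another application of Theorem 3 yields
$$\mathbb K(X_{\mathcal V};R)\simeq\mathbb K(X_{\mathcal V};\pi_0R)\simeq\Phi_{\mathcal V}(\pi_0R)\simeq\Phi_{\mathcal V}(R).$$
The statement about $K_i(\mathcal C_f)$ follows from Theorems 1(2) and 2.1.1(1) for $i\ge1$, and from Theorem 1(3) for $i=0$. ∎

## 7 Applications

In this section $\mathcal V$ contains all cyclic subgroups.

### 7.1 Algebraic K-theory of spaces

Let $\mathbb A(W)$ be the nonconnective K-theory of compact parametrized spectra over a space $W$. This is nonconnective A-theory; see [BCKW] for the comparison with the model of [UW].

Let $Y$ be a connected CW complex with fundamental group $G$ and universal cover $\widetilde Y$. The A-theoretic Farrell-Jones Conjecture for $Y$ asserts that
$$\operatorname*{colim}_{S\in\mathrm{Or}_{\mathcal V}G}\mathbb A(\widetilde Y\times_GS)\to\mathbb A(Y)\tag{5}$$
is an equivalence for $\mathcal V=\mathcal{VC}$.

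**Corollary 7.1.1.** *Linearization identifies the cofiber of (5) with $\Phi_{\mathcal V}(\mathbb Z)$. Hence the A-theoretic conjecture holds for $Y$ if and only if the K-theoretic conjecture holds for $\mathbb Z[G]$.*

*Proof.* Choose a simplicial group $\Gamma$ with $B\Gamma\simeq Y$. For $g\in G=\pi_0\Gamma$, let $\Gamma_g$ be the corresponding component. The spectra $\mathcal B_g=\Sigma^\infty_+\Gamma_g$ form a connective $G$-graded category with one object.

The category $\mathcal B*S$ arises by applying $\Sigma^\infty_+$ to the action groupoid of $\Gamma$ on $S$. The classifying space of this groupoid is naturally equivalent to $\widetilde Y\times_GS$. Modules over $\mathcal B*S$ are thus parametrized spectra over that space, and the cofiber of (5) is $\Phi_{\mathcal V}(\mathcal B)$. The graded ring $\pi_0\mathcal B$ is $\mathbb Z[G]$. Apply Theorem 3.2.2. ∎

### 7.2 Excision and descent

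**Corollary 7.2.1.** *For every group $G$, the functor $\Phi_{\mathcal V}$ takes Milnor squares of rings to cartesian squares. It extends to a cdh sheaf on quasi-compact quasi-separated schemes. Moreover:*

1. *If it vanishes on all henselian valuation rings, then it vanishes on every connective ring spectrum with commutative $\pi_0$.*
2. *If it vanishes on all smooth commutative $\mathbb Q$-algebras, then it vanishes on every connective ring spectrum whose $\pi_0$ is a commutative $\mathbb Q$-algebra.*

*Proof.* Extend $\Phi_{\mathcal V}$ to small stable $\infty$-categories $\mathcal T$ by using the functor
$$S\mapsto\mathbb K\big(\mathcal T\otimes\operatorname{Perf}(\mathbb S*S)\big),$$
where $\mathbb S$ is the sphere spectrum. Tensor products preserve exact sequences and filtered colimits. So the extension is a localizing invariant that preserves filtered colimits. It is truncating by Theorem 3. Truncating invariants satisfy excision and cdh descent [LT, Theorems B and E].

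By Theorem 3, it suffices to prove 1 and 2 for discrete rings.

Consider a cdh sheaf of spectra that preserves filtered colimits of rings. If it vanishes on henselian valuation rings, then it is zero [EHIK, Section 2.4]. This proves 1.

For 2, it suffices to show that $\Phi_{\mathcal V}(Y)=0$ for every separated scheme $Y$ of finite type over $\mathbb Q$. For smooth $Y$ this follows from Zariski descent. In general we use induction on the dimension. By cdh descent we may assume that $Y$ is reduced. Resolution of singularities gives an abstract blow-up square over $Y$ whose other corners are a smooth scheme and two schemes of smaller dimension. The invariant vanishes on these three corners, hence on $Y$. ∎

### 7.3 One-relator groups

Waldhausen defined a class $Cl$ of torsion-free groups which contains all torsion-free one-relator groups. He proved that $BG_+\wedge K(R)\to K(R[G])$ is an equivalence for $G\in Cl$ and $R$ regular noetherian [W, pp. 249–250].

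**Corollary 7.3.1.** *Let $G$ be a finitely generated one-relator group or a group in $Cl$.*

1. *The A-theoretic Farrell-Jones Conjecture holds for every connected CW complex with fundamental group $G$.*
2. *Let $R$ be a connective ring spectrum. Suppose that $\pi_0R$, modulo some nilpotent ideal, is regular noetherian or is a commutative $\mathbb Q$-algebra. Then $\Phi_{\mathcal{VC}}(R)=0$.*

*Proof.* By Theorem 3 and Corollaries 7.1.1 and 7.2.1, it suffices to show that $\Phi_{\mathcal{VC}}(R)=0$ for regular noetherian rings $R$.

A finitely generated one-relator group with torsion is hyperbolic, by Newman's spelling theorem [N]. In that case [BLR] applies. So let $G\in Cl$.

Waldhausen's theorem for the ring $R[\mathbb Z^n]$ gives $K_0(R[\mathbb Z^n])\cong K_0(R[\mathbb Z^n][G])$. The Bass-Heller-Swan decomposition is natural, so $K_{-n}(R[G])\cong K_{-n}(R)=0$ for $n\ge1$. Hence $BG_+\wedge\mathbb K(R)\to\mathbb K(R[G])$ is an equivalence. For a torsion-free group and a regular ring, this is equivalent to $\Phi_{\mathcal{VC}}(R)=0$ [RV, Proposition 16]. ∎

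Part 2 covers, for example, $\mathbb S$, $MU$, $ku$ and all Artinian rings.

Many one-relator groups were already within reach of [BKW], in particular the hyperbolic ones. According to the preprint [O], these include all finitely generated one-relator groups without Baumslag-Solitar subgroups. Corollary 7.3.1 needs no such hypothesis.

## References

[BFJR] A. Bartels, T. Farrell, L. Jones, H. Reich, *On the isomorphism conjecture in algebraic K-theory*, Topology 43 (2004).

[BLR] A. Bartels, W. Lück, H. Reich, *The K-theoretic Farrell-Jones conjecture for hyperbolic groups*, Invent. Math. 172 (2008).

[BR] A. Bartels, H. Reich, *Coefficients for the Farrell-Jones conjecture*, Adv. Math. 209 (2007).

[BGT] A. Blumberg, D. Gepner, G. Tabuada, *A universal characterization of higher algebraic K-theory*, Geom. Topol. 17 (2013).

[BM] A. Blumberg, M. Mandell, *Localization theorems in topological Hochschild homology and topological cyclic homology*, Geom. Topol. 16 (2012).

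[BCKW] U. Bunke, D.-C. Cisinski, D. Kasprowski, C. Winges, *Controlled objects in left-exact ∞-categories and the Novikov conjecture*, arXiv:1911.02338.

[BKW] U. Bunke, D. Kasprowski, C. Winges, *On the Farrell-Jones conjecture for localising invariants*, arXiv:2111.02490.

[CMM] D. Clausen, A. Mathew, M. Morrow, *K-theory and topological cyclic homology of henselian pairs*, J. Amer. Math. Soc. 34 (2021).

[DL] J. Davis, W. Lück, *Spaces over a category and assembly maps in isomorphism conjectures in K- and L-theory*, K-Theory 15 (1998).

[DGM] B. Dundas, T. Goodwillie, R. McCarthy, *The local structure of algebraic K-theory*, Springer, 2013.

[EHIK] E. Elmanto, M. Hoyois, R. Iwasa, S. Kelly, *Cdh descent, cdarc descent, and Milnor excision*, Math. Ann. 379 (2021).

[ES] E. Elmanto, V. Sosnilo, *On nilpotent extensions of ∞-categories and the cyclotomic trace*, Int. Math. Res. Not. (2022), arXiv:2010.09155.

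[ELPUW] N.-E. Enkelmann, W. Lück, M. Pieper, M. Ullmann, C. Winges, *On the Farrell-Jones conjecture for Waldhausen's A-theory*, Geom. Topol. 22 (2018).

[Fr] P. Freyd, *Splitting homotopy idempotents*, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966.

[G1] T. Goodwillie, *Cyclic homology, derivations, and the free loopspace*, Topology 24 (1985).

[G2] T. Goodwillie, *Relative algebraic K-theory and cyclic homology*, Ann. of Math. 124 (1986).

[LMMT] M. Land, A. Mathew, L. Meier, G. Tamme, *Purity in chromatically localized algebraic K-theory*, J. Amer. Math. Soc. 37 (2024), arXiv:2001.10425.

[LT] M. Land, G. Tamme, *On the K-theory of pullbacks*, Ann. of Math. 190 (2019).

[LR] W. Lück, H. Reich, *Detecting K-theory by cyclic homology*, Proc. London Math. Soc. 93 (2006).

[LRRV1] W. Lück, H. Reich, J. Rognes, M. Varisco, *Algebraic K-theory of group rings and the cyclotomic trace map*, Adv. Math. 304 (2017).

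[LRRV2] W. Lück, H. Reich, J. Rognes, M. Varisco, *Assembly maps for topological cyclic homology of group algebras*, J. Reine Angew. Math. 755 (2019).

[HA] J. Lurie, *Higher Algebra*, 2017.

[N] B. B. Newman, *Some results on one-relator groups*, Bull. Amer. Math. Soc. 74 (1968).

[O] OpenAI, *Baumslag-Solitar-free one-relator groups are hyperbolic*, preprint, September 2026.

[RV] H. Reich, M. Varisco, *Algebraic K-theory, assembly maps, controlled algebra, and trace methods*, arXiv:1702.02218.

[T] R. Thomason, *The classification of triangulated subcategories*, Compositio Math. 105 (1997).

[U] M. Ullmann, *Controlled algebra for simplicial rings and algebraic K-theory*, arXiv:1401.7852.

[UW] M. Ullmann, C. Winges, *On the Farrell-Jones conjecture for algebraic K-theory of spaces: the Farrell-Hsiang method*, Ann. K-Theory 4 (2019).

[W] F. Waldhausen, *Algebraic K-theory of generalized free products*, Ann. of Math. 108 (1978).
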